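# Polynomial-time codes within polylog(n)/√n of capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a channel of positive dispersion, communicating within $\varepsilon$ of capacity with small error probability $\delta$ requires block length of order $\varepsilon^{-2}\ln(1/\delta)$. We attain this length up to a polylogarithmic factor on every discrete memoryless channel, with polynomial-time encoding, decoding and randomized construction. The same bound holds for non-stationary sequences of channels. The best previous bounds for efficient codes, obtained from large-kernel polar codes, lose a small power of the block length. Our codes couple rank-one Gaussian observations across logarithmically many scales and are decoded by message passing.

## 1. Introduction

Rates and entropies are in nats.

### Previous results

Consider a discrete memoryless channel (DMC) with dispersion $V>0$. At length $n$ and fixed error probability $\delta<1/2$, the smallest possible gap to capacity is $\Theta(n^{-1/2})$ [1, 2]. When $\delta\to0$ subexponentially, it is $(1+o(1))\sqrt{2V\ln(1/\delta)/n}$ [3]. A basic question is how closely efficient codes can approach this limit.

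On erasure channels, random linear codes with Gaussian elimination attain it. On general channels, including the binary symmetric channel, the best results come from Arıkan's polar codes [4]. A family has *scaling exponent* at most $\mu$ if its gap is $O(n^{-1/\mu})$.

- Guruswami and Xia [5] and Hassani, Alishahi and Urbanke [6] proved that polar codes have a finite scaling exponent on binary-input symmetric channels. It is at most $4.63$ [7].
- Large kernels give exponent $2+\alpha$ for each fixed $\alpha>0$. This is due to Fazeli, Hassani, Mondelli and Vardy [8] for the erasure channel, and to Guruswami, Riazanov and Ye [9] for all binary-input symmetric channels.
- On every DMC, Wang and Duursma [10] obtained gap $n^{-a}$ and error $\exp(-n^b)$ for all fixed $a,b>0$ with $2a+b<1$. They did not give a polynomial-time construction.
- For non-stationary binary-input symmetric channels, Mahdavifar [11] obtained exponent $8.54$.

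In the large-kernel approach, the logarithm of the kernel size must be $\Omega(1/\alpha)$, and decoding on a general channel takes time exponential in the kernel size. Even if $\alpha$ tends to zero with $n$, polynomial time therefore leaves an excess factor $n^{\Omega(1/\log\log n)}$ in these bounds.

### The new result

We reduce the excess factor to a polylogarithm, uniformly in the error probability and without assuming stationarity.

Channels are given by their transition matrices. As is customary for soft-decision decoders, we count operations on real numbers, including $\exp$, $\ln$, square roots and comparisons. Randomized algorithms may draw uniform and Gaussian variables. "Polynomial time" means polynomial in $n$ and the output alphabet sizes, with an absolute exponent.

**Theorem 1.** For every finite input alphabet $\mathcal X$ there is a constant $C$ with the following property. Let $n\ge3$ and $0<\delta\le1/2$. Let $W_1,\dots,W_n$ be independent discrete channels with input alphabet $\mathcal X$, and let $P_1,\dots,P_n$ be input distributions such that
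$$\bar I:=\frac1n\sum_{i=1}^n I(P_i,W_i)\ge\frac1{\ln n}.$$
Then there is a code that uses each channel once, has average error probability at most $\delta$, and has rate
$$R\ \ge\ \bar I-C(\ln n)^{50}\sqrt{\frac{\ln(1/\delta)}{n}}.\tag{1}$$
Its encoder and decoder are deterministic and run in polynomial time. A randomized polynomial-time algorithm constructs such a code with probability at least $1-\delta$.

Taking identical channels and a capacity-achieving input distribution gives the following.

**Corollary 2.** Fix a DMC. For $\varepsilon,\delta\in(0,1/2]$, put $n_*=\varepsilon^{-2}\ln(1/\delta)$. There is a code of length $O(n_*\ln^{100}n_*)$ with rate within $\varepsilon$ of capacity and error probability at most $\delta$. Encoding, decoding and randomized construction take time $n_*^{O(1)}$.

To our knowledge, this is new already for the binary symmetric channel with constant $\delta$. The result is asymptotic: the exponents are large and unoptimized, whereas the decoders of [9, 10] run in quasi-linear time. We do not attain the dispersion constant.

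### Method

We send input symbols uncoded and give the receiver a description from which it can remove the noise. That description is sent over other channel uses in the same way. The main task is to make its cost exceed the conditional entropy by only about $\sqrt n$.

The description is a noisy real vector made of observations of pairs of symbols. We arrange the symbols in $O(\log n)$ levels. Each level has a quarter as many symbols in mid-decoding as the previous one, with twice the weight. As a result, all levels have fluctuations of the same order, and errors spread between levels like a simple random walk on a short path. They are therefore amplified only polylogarithmically (Section 3).

This lets the decoder follow a path of fixed points with no slack in the couplings. An area identity shows that the cost is essentially the conditional entropy (Section 4). Sections 5 and 6 turn the real vector into bits and assemble the code.

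We borrow several ideas:

- sections and decoding along orthogonal directions, from sparse superposition codes [12, 13];
- Gaussian conditioning [14, 15];
- spatial coupling [16], including its use for rank-one matrices [17];
- area theorems [18] and the I-MMSE identity [19];
- interval coding [21], channel simulation by importance sampling [22], and bits-back coding [23, 24].

The new ingredients are the multiscale coupling and its analysis at the scale of the random fluctuations.

## 2. Preliminaries

Implicit constants depend only on $|\mathcal X|$, and $n$ is sufficiently large in terms of $|\mathcal X|$. Fix $\lambda$ with $\ln n\le\lambda\le n$, and put
$$\rho=\sqrt\lambda,\qquad M=n^{1000},\qquad m=\ln M,\qquad k=\lceil m\rceil^3 .$$
The Euclidean norm is $|\cdot|$. Unless stated otherwise, noise vectors and matrices are independent and have independent standard Gaussian entries.

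A **section** is a random pair $(X,Y)$ in which $X$ takes at most $|\mathcal X|M$ values and every entry of the posterior $\pi=\Pr(X=\cdot\mid Y)$ is at most $1/M$. Let $e_X$ be the standard basis vector indexed by $X$.

An *observation at SNR $s$* is $\sqrt s\,e_X+g$, where $g$ is noise. Independent observations $z_i=b_ie_X+g_i$ are equivalent to one observation at SNR $\sum b_i^2$. They give the posterior
$$p=\operatorname{softmax}\Big(\ln\pi+\sum_i b_iz_i\Big),\qquad \operatorname{softmax}(h)_x=\frac{e^{h_x}}{\sum_{x'}e^{h_{x'}}}.$$
For the posterior $p$ at SNR $s$, define the *overlap*
$$q(s)=\mathbb E\,p(X)=1-\mathbb E|e_X-p|^2 .$$

**Lemma 3.**

(a) $0\le q'\le1$ and $\int_0^\infty(1-q(s))\,ds=2H(X\mid Y)$.

(b) $q(3m/2)\le n^{-3}$ and $q(12m/5)\ge1-n^{-3}$.

(c) For any probability vector $\pi$, the map $h\mapsto\operatorname{softmax}(\ln\pi+h)$ is $1$-Lipschitz from $\ell^\infty$ to $\ell^2$.

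*Proof.* (a) We use two standard identities for Gaussian observations. The derivative in $s$ of the mutual information is half the minimum mean-square error [19]. The derivative of that error is $-\mathbb E\operatorname{tr}\Sigma^2$, where $\Sigma$ is the posterior covariance [20]. Apply them conditionally on $Y$, and note that $\operatorname{tr}\Sigma\le1$.

(b) If the observation is replaced by pure noise, the resulting vector $p$ satisfies $\mathbb E\,p(X)\le1/M$. Under the true law, the log-likelihood ratio against pure noise is $N(s/2,s)$. Split according to whether it exceeds $7m/8$. At $s=3m/2$ this gives $q(s)\le e^{-m/8}+e^{-m/192}\le n^{-3}$.

At $s=12m/5$, guess the unique coordinate of the observation that exceeds $1.45\sqrt m$. This fails with probability at most $e^{-m/250}+|\mathcal X|Me^{-1.05m}$. The minimum mean-square error is at most twice that probability.

(c) The derivative in direction $h$ has squared norm $\sum_xp_x^2(h_x-\langle p,h\rangle)^2\le\operatorname{Var}_p(h)\le|h|_\infty^2$. ∎

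For $L+2\le m$, let $A$ act on vectors indexed by $0,\dots,L$ by $(Ax)_\ell=(x_{\ell-1}+x_{\ell+1})/2$. Quantities at nonexistent levels are always zero. We have
$$\|A\|=\cos\frac{\pi}{L+2}\le e^{-1/m^2},\qquad \sum_{r\ge0}A^r\mathbf 1\le\frac{m^2}{4}\mathbf 1.\tag{2}$$
The second bound holds because $x_\ell=(\ell+1)(L+1-\ell)$ solves $x=Ax+\mathbf 1$.

## 3. Estimation along a chain of scales

Let $a_\ell=2^\ell a_0$, for $0\le\ell\le L$, be powers of two with $a_0\ge1/\sqrt{2n}$ and $a_L\le1/\rho$. A **batch** at level $\ell$ is a set of $1/(2a_\ell^2)$ sections.

In this section each level contains at most $2m$ batches, and all sections are independent. Section $j$ comes with $Y_j$ and an individual observation at a known SNR $s_j\ge0$. Let $\pi_j$ be the resulting posterior.

Let $\beta_\ell$ be the concatenation of the vectors $\sqrt{a_\ell}\,e_{X_j}$ at level $\ell$. Its norm is deterministic, and $|\beta_\ell|^2\le m/a_\ell\le n$. The decoder also sees
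$$Z_\ell=\beta_\ell\beta_{\ell+1}^{\mathsf T}+G_\ell\quad(\ell<L),\qquad C_{r,\ell}=\sqrt\rho\,\beta_\ell+g_{r,\ell}\quad(1\le r\le k).\tag{3}$$
Put $\Gamma_\ell(\tau)=a_\ell\sum_{j\text{ at level }\ell}q_j(s_j+a_\ell\tau)$.

**Lemma 4.** Suppose that numbers $0\le Q^*_\ell\le|\beta_\ell|^2$ and $\tau^*_\ell=Q^*_{\ell-1}+Q^*_{\ell+1}$ satisfy
$$\Gamma_\ell(\tau)\ge Q_\ell^*-\tfrac12(\tau_\ell^*-\tau)^+-2\qquad\text{for all }\ell\text{ and all }\tau\ge0.\tag{4}$$
Then a randomized polynomial-time algorithm outputs probability vectors $\hat p_j$ with the following property. With probability at least $1-ne^{-\lambda}$, there are nonnegative numbers $\tau_\ell\ge\tau_\ell^*-O(m^{14}\rho)$ such that every batch $B$ at every level $\ell$ satisfies
$$a_\ell\sum_{j\in B}|e_{X_j}-\hat p_j|^2\le a_\ell\sum_{j\in B}\big(1-q_j(s_j+a_\ell\tau_\ell)\big)+O(m^{11}\rho).\tag{5}$$

### The algorithm

There are $k$ rounds. Each round visits the levels $0,\dots,L$ in order. Visit $i$ produces a vector $v_i$, an integer $\hat b_i$, and a message for each neighbouring level. Let $\Pi_\ell$ be the orthogonal projection onto the span of the vectors produced so far at level $\ell$.

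When a receiving level is understood, $z_i$ denotes the message it received from visit $i$. A sum over $i$ runs over its messages so far, of which there are at most $2k$. A sum over $u<i$ runs over the visits to the receiving level that preceded visit $i$.

A visit to level $\ell$ in round $r$ has four steps.

1. Compute
$$\hat h=\sum_i\hat b_i\Big(z_i+\hat b_i\sum_{u<i}\hat b_uv_u\Big),\qquad \hat p_j=\operatorname{softmax}(\ln\pi_j+\sqrt{a_\ell}\,\hat h_j),$$
where $\hat h_j$ is the block belonging to section $j$. Put $\hat\beta=\sqrt{a_\ell}\,(\hat p_j)_j$.
2. Let $v$ be $(I-\Pi_\ell)\hat\beta$ normalized to unit length, or $v=0$ if that vector vanishes. Update $\Pi_\ell$.
3. Let $\hat b$ be the integer nearest to $\langle v,C_{r,\ell}\rangle/\sqrt\rho$.
4. With fresh noise $g,g'$, send
$$(I-\Pi_{\ell+1})Z_\ell^{\mathsf T}v+\Pi_{\ell+1}g\qquad\text{and}\qquad(I-\Pi_{\ell-1})Z_{\ell-1}v+\Pi_{\ell-1}g'$$
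to levels $\ell+1$ and $\ell-1$ respectively. If $v=0$, send $g$ and $g'$ instead.

The output consists of the vectors $\hat p_j$ from round $k$.

### Proof of Lemma 4

**Step 1: each message has fresh noise.** For a visit $i$ to level $\ell$, put $b_i=\langle v_i,\beta_\ell\rangle$.

For the analysis, first reveal all sections, their individual observations, and the vectors $C_{r,\ell}$. Then reveal each product $G_\ell^{\mathsf T}v$ or $G_{\ell-1}v$, and each fresh noise vector, when it is used. Every query vector is determined by what has already been revealed.

Orthogonal components of a Gaussian matrix are independent. By induction, the restriction of $G_\ell$ to the orthogonal complements of its previous left and right queries is therefore conditionally standard Gaussian. Each new $v$ is orthogonal to the previous queries on its side. Hence a message to a level with signal $\beta$ has the form
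$$z_i=b_i\Big(\beta-\sum_{u<i}b_uv_u\Big)+\xi_i,$$
where $\xi_i$ is standard Gaussian and independent of everything revealed earlier.

The vector $v_i$ is also independent of the noise $g_{r,\ell}$ used to compute $\hat b_i$. So $|\hat b_i-b_i|\le\sqrt{2\rho}+1/2$, except with probability $2e^{-\lambda}$.

**Step 2: reduction to finitely many scripts.** Round $b_i$ toward zero to a multiple $\bar b_i$ of $e^{-5\lambda}$. Define $\bar\xi_i$ by
$$z_i=\bar b_i\Big(\beta-\sum_{u<i}\bar b_uv_u\Big)+\bar\xi_i.\tag{6}$$
The shift $\bar\xi_i-\xi_i$ is determined before $\xi_i$ is revealed. Its norm is at most $e^{-5\lambda}\sqrt n(1+\sqrt k)\le e^{-4\lambda}$.

Consider the joint law of the sections, their individual observations, and all the vectors $\bar\xi_i$. By the chain rule for relative entropy and Pinsker's inequality, it is within total variation $e^{-\lambda}$ of the *ideal law*, in which the $\bar\xi_i$ are independent noise.

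A **script** is a list of pairs $(\bar b_i,\hat b_i)\in e^{-5\lambda}\mathbb Z\times\mathbb Z$, one for each visit, such that $|\bar b_i|\le|\beta_\ell|$ at the visited level and $|\hat b_i-\bar b_i|\le3\sqrt\rho$. There are at most $2m^4$ visits, and hence at most $\exp(12m^4\lambda)$ scripts. The actual list is a script except with probability $4m^4e^{-\lambda}$.

Any script defines a simulated run: perform steps 1 and 2 of the algorithm using the scripted numbers, with messages defined by (6). For the actual script, this reproduces the actual run.

We now show that under the ideal law, except with probability $m^{O(1)}e^{-\lambda}$, inequality (5) holds **for every script, visit and batch**, with $\tau_\ell=\sum_i\bar b_i^2$.

**Step 3: comparison with an exact posterior.** A noise block $\xi$ satisfies $\mathbb E\exp(|\xi|_\infty^2/4)\le\sqrt2\,|\mathcal X|M\le e^{2m}$. Every batch has $|B|\ge\lambda/2$. By Markov's inequality and a union bound, we may therefore assume
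$$\sum_{j\in B}|\bar\xi_{i,j}|_\infty^2\le12m|B|\qquad\text{for all messages and batches.}\tag{7}$$
This event does not depend on the script.

Fix a script, a visit to level $\ell$, and a batch $B$ at that level. Write $a=a_\ell$ and $\beta=\beta_\ell$. Define
$$z_i^\circ=\bar b_i\beta+\bar\xi_i,\qquad h^\circ=\sum_i\bar b_iz_i^\circ,\qquad p_j^\circ=\operatorname{softmax}(\ln\pi_j+\sqrt a\,h_j^\circ).$$
Let $\mathcal F$ be generated by the posteriors $\pi_j$ at this level and by the vectors $z_i^\circ$ for its messages so far.

The script is deterministic. Thus, given $\mathcal F$, the $X_j$ at this level are independent with laws $p_j^\circ$. These are the exact posteriors at SNR $s_j+a\tau_\ell$. Moreover, (6) shows by induction that the simulated vectors $v_u$ and $\hat p_j$ at this level are $\mathcal F$-measurable.

Substituting (6) into the definition of $\hat h$ gives
$$\hat h-h^\circ=\sum_i(\hat b_i-\bar b_i)\bar\xi_i+f,$$
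where
$$f=\sum_i(\hat b_i-\bar b_i)\bar b_i\beta+\sum_i\hat b_i\sum_{u<i}(\hat b_i\hat b_u-\bar b_i\bar b_u)v_u .$$
Since $\rho\le1/a$, all the scalars $\bar b,\hat b$ here are $O(\sqrt{m/a})$, as is $|\beta|$. The nonzero $v_u$ are orthonormal. Hence $|f|=O(k^{3/2}\sqrt\rho\,m/a)$. Lemma 3(c), Cauchy–Schwarz and (7) give
$$\begin{aligned}D:=a\sum_{j\in B}|\hat p_j-p_j^\circ|^2&\le2a^2|f|^2+36a^2k\rho\sum_i\sum_{j\in B}|\bar\xi_{i,j}|_\infty^2\\&=O(k^3m^2\rho)=O(m^{11}\rho).\end{aligned}\tag{8}$$

**Step 4: concentration.** The left side of (5) equals
$$a\sum_{j\in B}|e_{X_j}-p_j^\circ|^2+2a\sum_{j\in B}\langle e_{X_j}-p_j^\circ,\;p_j^\circ-\hat p_j\rangle+D.$$
Put $\Lambda=13m^4\lambda$.

The first sum has $1/(2a^2)$ independent terms in $[0,2a]$. Its mean is the sum on the right of (5). By Hoeffding's inequality, it exceeds its mean by more than $\sqrt\Lambda=O(m^2\rho)$ with probability at most $e^{-\Lambda}$.

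Given $\mathcal F$, the terms of the second sum are independent and centred. The $j$th lies in an interval of length at most $2\sqrt2\,a|p_j^\circ-\hat p_j|$. So, except with probability $e^{-\Lambda}$, this sum is at most
$$2\sqrt{aD\Lambda}\le D+a\Lambda\le D+13m^4\rho .$$

Neither tail bound conditions on (7). Take a union bound over scripts, visits and batches, and then intersect with (7). By (8), this proves the claim of Step 2. Consequently, with probability at least $1-ne^{-\lambda}$, inequality (5) holds at every visit of the actual run.

**Step 5: convergence.** Let $Q_\ell=|\Pi_\ell\beta_\ell|^2$. This is the sum of $b_u^2$ over the visits to level $\ell$ so far, so it never decreases. At a visit to level $\ell$,
$$\tau_\ell=\sum_i\bar b_i^2\ge Q_{\ell-1}+Q_{\ell+1}-1.$$
After the visit, $\hat\beta$ lies in the range of $\Pi_\ell$. Summing (5) over the batches gives
$$Q_\ell\ge|\beta_\ell|^2-|\beta_\ell-\hat\beta|^2\ge\Gamma_\ell(\tau_\ell)-O(m^{12}\rho).$$
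Let $d^{(r)}_\ell=(Q_\ell^*-Q_\ell)^+$ after round $r$. By (4),
$$d^{(r)}\le A\,d^{(r-1)}+O(m^{12}\rho)\mathbf 1,\qquad d^{(0)}\le n\mathbf 1.$$
Now (2) gives $d^{(k-1)}\le O(m^{14}\rho)\mathbf 1$. Hence $\tau_\ell\ge\tau_\ell^*-O(m^{14}\rho)$ in round $k$. ∎

## 4. A Gaussian description of nearly minimal energy

Call $N$ **admissible** if it has the form $2\cdot4^i$ and $m^{40}\lambda\le N\le n$.

**Proposition 5.** Let $N$ be admissible, and suppose we are given the laws of $N$ independent sections. We can add $O(mN)$ independent sections, each uniform on $\{1,\dots,M\}$ with no side information, and construct two maps of the whole tuple $X=(X_j)$. One is a real vector $\mu(X)$ and the other is a bit string $\operatorname{syn}(X)$. They have these properties.

1. The energy $E=|\mu(X)|^2$ does not depend on $X$, and
$$N\le E\le2\sum_jH(X_j\mid Y_j)+O(m^{19}\sqrt{N\lambda}).$$
2. The string $\operatorname{syn}(X)$ has fixed length $O(m^{17}\sqrt{N\lambda})$.
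3. From $(Y_j)$, $\operatorname{syn}(X)$ and $\mu(X)+g$, a decoder recovers $X$ with probability at least $1-n^2e^{-\lambda}$.

All algorithms run in polynomial time. The construction is randomized and fails with probability at most $e^{-2n}$.

The proof occupies the rest of this section.

### 4.1 The levels

Put $a_0=1/\sqrt{2N}$ and $a_\ell=2^\ell a_0$. Let $L$ be the largest integer with $a_L\le1/(m^{15}\rho)$. Then $2\le L\le m-2$.

A section $j$ at level $\ell$ has *weight* $\alpha_j=a_\ell$. The *mass* of a set of sections is its total weight, so a batch has mass $1/(2a_\ell)$.

Level $0$ is the single batch of given sections. Its mass is $T_0=1/(2a_0)$. Put $w=\lceil m\rceil/a_0$. For $1\le\ell\le L$, level $\ell$ is an ordered list of added sections of total mass $T_\ell=(\ell+1)^2w$, divided into consecutive batches. The number of batches is an integer, and
$$T_{\ell-1}+T_{\ell+1}>2T_\ell+w\qquad(0\le\ell<L).\tag{9}$$
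There are $\sum_\ell T_\ell/a_\ell=O(mN)$ sections, of total mass $O(m^4\sqrt N)$. Levels $L-1$ and $L$ together contain only $O(m^{18}\rho\sqrt N)$ sections.

For each section, compute a nondecreasing step function $\hat q_j:\mathbb R\to[0,1]\cap n^{-3}\mathbb Z$ such that

- $\hat q_j=0$ on $(-\infty,3m/2]$ and $\hat q_j=1$ on $[5m/2,\infty)$;
- $|\hat q_j-q_j|\le n^{-2}$ on $[0,\infty)$.

Use the same function for all added sections. To obtain these functions, estimate $q_j$ on a grid of spacing $n^{-3}$ in $[3m/2,5m/2]$, with $n^8$ samples per point. Then take running maxima and round. By Lemma 3 and Hoeffding's inequality, this succeeds for all sections except with probability $e^{-2n}$. The rest of the construction is deterministic.

At level $0$, set $c_j=3m/2$. If $j$ is in position $i=0,1,\dots$ of level $\ell\ge1$, set $c_j=3m/2-2a_\ell^2i$. Define
$$F_\ell(\tau)=a_\ell\sum_{j\text{ at level }\ell}\hat q_j(c_j+a_\ell\tau).$$
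This function is nondecreasing, and $F_\ell(0)=0$. It also satisfies
$$F_\ell(\tau+d)-F_\ell(\tau)\le d/2+1\qquad(\tau,d\ge0).\tag{10}$$
For $\ell=0$, this follows from $q_j'\le1$ and $Na_0^2=1/2$. For $\ell\ge1$, the difference $F_\ell(\tau+2a_\ell)-F_\ell(\tau)$ telescopes and is at most $a_\ell$, which implies (10).

Counting the sections with $c_j+a_\ell\tau\ge5m/2$ shows that
$$F_\ell(\tau)\ge\min\{T_\ell,\ (\tau-w)/2\}.\tag{11}$$
All sections at level $\ell$ reach $5m/2$ once $\tau\ge2T_\ell+w$.

### 4.2 The schedule

For integer times $0\le t\le t_*:=2T_L+w$, set $\theta_L(t)=t$. Let $(\theta_\ell(t))_{\ell<L}$ be the least nonnegative solution of
$$\theta_\ell=F_{\ell-1}(\theta_{\ell-1})+F_{\ell+1}(\theta_{\ell+1})\qquad(0\le\ell<L).\tag{12}$$
Monotone iteration from zero finds this solution in polynomial time, because each $\hat q_j$ can increase at most $n^3$ times. The solution is zero at $t=0$ and is nondecreasing in $t$.

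For section $j$ at level $\ell$, define its *scheduled SNR* and *scheduled overlap* by
$$\sigma_j(t)=c_j+a_\ell\theta_\ell(t),\qquad\varphi_j(t)=\hat q_j(\sigma_j(t)).$$

**The schedule takes small steps.** Let $\Delta_\ell$ be the increase of $F_\ell(\theta_\ell(t))$ in one time step. By (10) and (12), $\Delta\le A\Delta+2\cdot\mathbf 1$. Thus $\Delta_\ell\le m^2/2$ by (2), and
$$0\le\sigma_j(t)-\sigma_j(t-1)\le\alpha_jm^2\le1.\tag{13}$$

**The schedule finishes.** Put $D_\ell=T_\ell-F_\ell(\theta_\ell(t_*))$. Then $D_L=0$. Suppose that the maximum of these numbers is positive and is attained at $\ell$. By (9) and (12),
$$\theta_\ell(t_*)\ge T_{\ell-1}+T_{\ell+1}-2D_\ell>2F_\ell(\theta_\ell(t_*))+w.$$
This contradicts (11). So every $D_\ell$ is zero. It follows that $\theta_\ell(t_*)\ge2T_\ell+w$ at every level, and hence $\sigma_j(t_*)\ge5m/2$ for all $j$.

**Few batches are active at once.** A batch *starts* at the first time when one of its sections has $\sigma_j(t)>3m/2$. It *ends* at the first time when all its sections have $\sigma_j(t)\ge5m/2$. The batch and its sections are *active* between these times, inclusive. The value $\varphi_j(t)$ can differ from $\varphi_j(t-1)$ only if $j$ is active at time $t$.

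Scheduled SNRs within a batch differ by less than $1$. By (13), the largest scheduled SNR in an active batch lies in $(3m/2,\,5m/2+2]$. These largest values differ by exactly $1$ between consecutive batches. Therefore each level has at most $m+3$ active batches, and
$$a_\ell\cdot(\text{active mass at levels }\ell-1\text{ and }\ell+1)\le\tfrac54(m+3).\tag{14}$$

### 4.3 The description

Write $i\sim j$ if the sections $i,j$ are at adjacent levels and are active at some common time.

For $j$ at a level $\ell<L$, define the *offset*
$$o_j=c_j+\alpha_j\cdot(\text{mass at levels }\ell\pm1\text{ that ends before }j\text{ starts}).$$
At level $L$, set $o_j=5m/2$.

Suppose $j$ is below level $L$ and is active at time $t$. Consider a section $i$ at an adjacent level with $i\not\sim j$. Either it ended before $j$ started, so $\varphi_i(t)=1$, or it starts after $j$ ends, so $\varphi_i(t)=0$. Therefore (12) gives
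$$\sigma_j(t)=o_j+\sum_{i\sim j}\alpha_i\alpha_j\varphi_i(t).\tag{15}$$
When $j$ starts, only active sections contribute to this sum. By (14),
$$o_j\ge\tfrac32m-1-\tfrac54(m+3)\ge1 .$$
In particular, every offset is positive.

Let $\mu(X)$ be the concatenation of

- $\sqrt{o_j}\,e_{X_j}$, for each section $j$;
- $\sqrt{\alpha_i\alpha_j}\,e_{X_i}e_{X_j}^{\mathsf T}$, for each unordered pair $i\sim j$;
- $k$ copies of $\sqrt{\rho\alpha_j}\,e_{X_j}$, for each section $j$.

Its dimension is polynomial in $n$. Its squared norm does not depend on $X$ and is at least $N$.

Identify the section alphabets with subsets of a field of size $2^{\lceil\log_2(|\mathcal X|M)\rceil}$. For each batch at level $\ell$, include in $\operatorname{syn}(X)$ its syndrome under a Reed–Solomon code with $2\lceil m^{12}\rho/a_\ell\rceil$ check symbols. This number is smaller than the batch size. The cost is $O(m^{13}\rho)$ bits per unit mass, which proves property 2.

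### 4.4 The energy

Define
$$\Phi(\varphi)=\sum_jo_j\varphi_j+\sum_{\{i,j\}:\,i\sim j}\alpha_i\alpha_j\varphi_i\varphi_j .$$
Then $E=\Phi(\mathbf 1)+O(m^7\rho\sqrt N)$.

The path $\varphi(t)$ increases from $\mathbf 0$ to $\mathbf 1$. Since $\Phi$ is quadratic with nonnegative coefficients,
$$\Phi(\mathbf 1)\le\sum_j\sum_{t\ge1}\big(\varphi_j(t)-\varphi_j(t-1)\big)\,\partial_j\Phi(\varphi(t)).\tag{16}$$

Let $j$ be below level $L$. By (15), $\partial_j\Phi(\varphi(t))=\sigma_j(t)$ whenever the increment is nonzero. By (13), the contribution of $j$ to (16) is at most
$$\alpha_jm^2+\int_0^\infty\sum_{t:\,\sigma_j(t-1)>s}\big(\varphi_j(t)-\varphi_j(t-1)\big)\,ds\ \le\ \alpha_jm^2+\int_0^\infty(1-\hat q_j(s))\,ds.$$
By Lemma 3(a), this is at most $2H(X_j\mid Y_j)+\alpha_jm^2+3mn^{-2}$. The error terms sum to $O(m^6\sqrt N)$.

Level $L$ contributes at most the sum of its offsets, plus the sum of $\alpha_i\alpha_j$ over coupled pairs between levels $L-1$ and $L$. For $j$ at level $L-1$, apply (14) and (15) at the time $j$ ends. Each $i\sim j$ is then either active or has $\varphi_i=1$, so $\sum_{i\sim j}\alpha_i\alpha_j=O(m)$.

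Thus level $L$ contributes $O(m)$ for each section in the top two levels, which is $O(m^{19}\rho\sqrt N)$ in total. This proves property 1.

### 4.5 Decoding

For $t=1,\dots,t_*$, we recover the batches that end at time $t$. We analyse time $t$ in the experiment where the true values of all earlier-ending batches are supplied. The actual decoder can fail only if one of these experiments fails, so a union bound will suffice.

Let $j$ be active. For each $i\sim j$ that has already ended, select the row or column indexed by $X_i$ in their pair observation. Together with the offset observation, these give an individual observation of $X_j$ at SNR
$$s_j=o_j+\sum_{i\sim j,\ i\text{ ended before }t}\alpha_i\alpha_j .$$
All active sections at adjacent levels are coupled. Their pair observations therefore form the matrices $Z_\ell$ of (3). The third part of $\mu$ supplies the vectors $C_{r,\ell}$. These observations use disjoint noise coordinates, so the active sections form an instance of Section 3.

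Put $Q_\ell^*=a_\ell\sum\varphi_j(t)$, summed over the active sections at level $\ell$. For $\ell<L$, equation (15) reads
$$\sigma_j(t)=s_j+a_\ell\tau_\ell^*.$$
Given $\tau\ge0$, put $d=(\tau_\ell^*-\tau)^+$, so that $d\le\theta_\ell(t)$. By monotonicity and (10),
$$\begin{aligned}\Gamma_\ell(\tau)&\ge a_\ell\sum_{j\text{ active at level }\ell}\hat q_j(\sigma_j(t)-a_\ell d)-1\\&\ge Q_\ell^*-\big[F_\ell(\theta_\ell(t))-F_\ell(\theta_\ell(t)-d)\big]-1\\&\ge Q_\ell^*-d/2-2.\end{aligned}$$
At level $L$ we have $s_j\ge5m/2$, so $\Gamma_L(\tau)\ge Q_L^*-1$. Thus (4) holds, and we apply Lemma 4.

Let $B$ be a batch at level $\ell$ that ends at time $t$. Since $a_\ell\le1/(m^{15}\rho)$, every $j\in B$ has
$$s_j+a_\ell\tau_\ell\ge5m/2-1\ge12m/5 .$$
Lemma 3(b) and (5) give $\sum_{j\in B}|e_{X_j}-\hat p_j|^2=O(m^{11}\rho/a_\ell)$.

Guess each $X_j$ by a largest coordinate of $\hat p_j$. A wrong guess contributes at least $1/2$ to this sum. There are therefore at most $m^{12}\rho/a_\ell$ wrong guesses, and Reed–Solomon syndrome decoding corrects them.

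Finally, $t_*=O(m^3\sqrt N)\le n$. A union bound over $t$ proves property 3. ∎

## 5. From the Gaussian description to bits

We use the following **embedding**. Let $P$ be a product distribution on finite sequences. Divide $[0,1)$ into half-open intervals of lengths $P(z)$, in lexicographic order. Given a shared uniform $U\in[0,1)$, map a $K$-bit integer $u$ to the sequence $z$ whose interval contains $U+u2^{-K}\bmod1$.

For every fixed $u$, the output has law $P$. If $P(z)\le2^{-K}$, then $z$ and $U$ determine $u$. Both directions take polynomial time, as in arithmetic coding.

**Proposition 6.** Let $N$ be admissible, and take $N$ independent channels $W_i$ with input distributions $P_i$. There are integers $K_{\rm in},K_{\rm out}$ with
$$K_{\rm out}=O(m^3N),\qquad(K_{\rm in}-K_{\rm out})\ln2\ge\sum_{i=1}^NI(P_i,W_i)-O(m^{19}\sqrt{N\lambda}),$$
and a polynomial-time encoder and decoder that share a random seed, as follows.

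The encoder maps a $K_{\rm in}$-bit string to $N$ channel inputs and a $K_{\rm out}$-bit string. The decoder receives the latter string and the channel outputs. For every original string, it recovers that string except with probability $O(n^2e^{-\lambda})$.

The construction takes randomized polynomial time and fails with probability at most $e^{-2n}$.

*Proof.* For $j\le N$, let $X_j$ consist of a channel input with law $P_j$ and an independent uniform element of $\{1,\dots,M\}$. Let $Y_j$ be the channel output. Apply Proposition 5 to these sections. Including the added sections, we have
$$H(X)-\sum_jH(X_j\mid Y_j)=\sum_{i=1}^NI(P_i,W_i),\qquad E=O(m^2N).\tag{17}$$

**First embedding.** Embed
$$K_1=\Big\lfloor\big(H(X)-\sqrt{2|\mathcal X|N\lambda}\big)/\ln2\Big\rfloor$$
bits into $X$, and transmit the channel inputs that $X$ contains.

The only random part of $-\ln P(X)$ is a sum of $N$ independent nonnegative variables, each with second moment at most $|\mathcal X|$. Chernoff's bound, with $e^{-x}\le1-x+x^2/2$ for $x\ge0$, shows that $P(X)\le2^{-K_1}$ except with probability $e^{-\lambda}$.

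**Second embedding.** Put $J=\lceil E\rceil$ and $\nu=\mu(X)/\sqrt J$, so that $|\nu|\le1$. Let $S$ be a power of two in $[n^4,2n^4)$. The seed contains independent standard Gaussian vectors $\zeta_{r,i}$ for $r\le J$ and $i\le S$. Define
$$\omega(z)=e^{\langle\nu,z\rangle-|\nu|^2/2},\qquad \bar\omega_r=\frac1S\sum_i\omega(\zeta_{r,i}),\qquad p_r(i)=\frac{\omega(\zeta_{r,i})}{S\bar\omega_r}.$$
Using an independent shift $U$, embed a further
$$K_2=\Big\lfloor\big(J\ln S-E/2-\sqrt{2E\lambda}-\lambda\big)/\ln2\Big\rfloor$$
bits into indices $(i_1,\dots,i_J)$ with law $\prod_rp_r$. Both $K_1$ and $K_2$ are positive.

The output string consists of these indices and $\operatorname{syn}(X)$. Put $K_{\rm in}=K_1+K_2$. The stated length bounds follow from (17) and Proposition 5.

**Recovering $X$.** The decoder forms $Z=J^{-1/2}\sum_r\zeta_{r,i_r}$. Fix $X$, and let $\omega_1,\dots,\omega_{S-1}$ be independent copies of $\omega(g)$, with average $\omega'$. These variables have mean $1$, second moment at most $e$, and inverse second moment at most $e^3$. By Cauchy–Schwarz and Jensen's inequality,
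$$\mathbb E|1/\omega'-1|\le\sqrt{\mathbb E(\omega'-1)^2\;\mathbb E(\omega')^{-2}}=O(S^{-1/2}).$$
Hence
$$\kappa:=\mathbb E\frac{S}{\omega_1+\dots+\omega_{S-1}}\le1+O(n^{-2}),\qquad\text{so}\qquad\kappa^J\le2 .$$
The density of $\zeta_{r,i_r}$ at $z$, relative to $N(\nu,I)$, is
$$\mathbb E\frac{S}{\omega(z)+\omega_1+\dots+\omega_{S-1}}\le\kappa .$$
Given $X$, the selected vectors are independent of one another and of the channel outputs. Thus the conditional law of $Z$ is at most twice $N(\mu(X),I)$. Proposition 5 recovers $X$ except with probability $2n^2e^{-\lambda}$.

**Recovering the bits.** Knowing $X$, the decoder recomputes the distributions $p_r$. We have
$$-\ln\prod_rp_r(i_r)=J\ln S+\sum_r\ln\bar\omega_r-\langle\mu(X),Z\rangle+E/2 .$$
Since $\mathbb E[1/\bar\omega_r]\le\kappa$, Markov's inequality gives
$$\Pr\Big(\sum_r\ln\bar\omega_r<-\lambda\Big)\le2e^{-\lambda}.$$
The density bound gives
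$$\Pr\big(\langle\mu(X),Z\rangle>E+\sqrt{2E\lambda}\big)\le2e^{-\lambda}.$$
Outside these events, $\prod_rp_r(i_r)\le2^{-K_2}$. The decoder can then invert both embeddings. ∎

## 6. Proof of Theorem 1

By increasing $C$, we may assume that $n$ is large. Put
$$\lambda=\ln(n^4/\delta^2),\qquad n_0=\lceil m^{49}\sqrt{n\lambda}\,\rceil,\qquad I_i=I(P_i,W_i).$$
Then $n_0=O\big((\ln n)^{50}\sqrt{n\ln(1/\delta)}\big)$. If $\sum I_i<2n_0\ln|\mathcal X|$, a code with one codeword satisfies (1). Assume otherwise. In particular, $n_0\le n/2$ and $\lambda\le n$.

Order the channels so that $I_1\ge\dots\ge I_n$. The channels after the first $n_0$ have average information at least $1/(2\ln n)\ge1/m$. Consequently,
$$I_i\ge\frac1m\quad(i\le n_0),\qquad\sum_{n_0<i\le n'}I_i\ge\frac{n'-n_0}{m}\quad(n_0\le n'\le n).\tag{18}$$

**A low-rate code on the first $n_0$ channels.** For a channel $W$, put $\eta=1-\sum_y\min_xW(y\mid x)$. Then $W$ is a degraded version of an erasure channel that delivers its input with probability $\eta$. So its mutual information is at most $\eta\ln|\mathcal X|$. Also, $\eta$ is at most $|\mathcal X|$ times the largest total variation distance between two rows of $W$.

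By (18), each of the first $n_0$ channels therefore has two inputs at total variation distance $\Omega(1/m)$. Their Bhattacharyya coefficient is $\exp(-\Omega(m^{-2}))$. Repeating a bit over $\Theta(m^3)$ channels, with maximum-likelihood decoding, makes its error probability at most $n^{-2}$.

Concatenate this repetition code with a rate-$1/2$ Reed–Solomon code over a field of size $2^{\lceil\log_2n\rceil}$. The outer code has length $\Omega(n_0/m^4)\ge\lambda$. Its symbol errors are independent and have probability at most $1/n$. We obtain a polynomial-time code that carries
$$B_0=\Omega(n_0/m^3)$$
bits with error probability at most $e^{-\lambda}$.

**The remaining channels.** While $n_{r-1}<n$, let $N_r$ be the largest number of the form $2\cdot4^i$ that does not exceed $n_{r-1}/m^8$, and put $n_r=\min\{n,\ n_{r-1}+N_r\}$. Each $N_r$ is admissible, because $N_r\ge n_0/(4m^8)\ge m^{40}\lambda$. There are $O(m^9)$ stages.

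At stage $r$, apply Proposition 6 to the channels $n_{r-1}+1,\dots,n_r$, with an independent seed. Pad the last stage with trivial channels if necessary. Define
$$B_r=B_{r-1}+K_{\rm in}^{(r)}-K_{\rm out}^{(r)} .$$
The losses in Proposition 6 sum to $O(m^{28}\sqrt{n\lambda})=o(B_0)$. Hence
$$B_r\ln2\ge\tfrac12B_0\ln2+\sum_{n_0<i\le n_r}I_i.\tag{19}$$
Together with (18), this gives $B_r\ge n_r/m^4$. Thus
$$K_{\rm out}^{(r)}=O(n_{r-1}/m^5)\le B_{r-1},$$
or equivalently $K_{\rm in}^{(r)}\le B_r$.

**Encoding and decoding.** The message has $B_s$ bits, where $s$ is the last stage. Process the stages in decreasing order. Stage $r$ takes the first $K_{\rm in}^{(r)}$ bits of the current $B_r$-bit string, produces its channel inputs, and replaces those bits by its $K_{\rm out}^{(r)}$ output bits. This leaves $B_{r-1}$ bits. The final $B_0$ bits are sent with the low-rate code.

The receiver decodes the low-rate code and then inverts the stages in increasing order. By (19),
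$$B_s\ln2\ge\sum_{i=1}^nI_i-n_0\ln|\mathcal X|,$$
which gives (1).

**Error probability.** For a fixed message, the input to a stage is independent of that stage's seed and channel noise. A union bound shows that the error probability, averaged over the seeds, is at most
$$O(m^9n^2e^{-\lambda})\le n^3e^{-\lambda}=\delta^2/n .$$
Draw all seeds once, including the decoder's own random variables, and make them part of the code. By Markov's inequality, the resulting deterministic code has average error greater than $\delta$ with probability at most $\delta/n$.

The estimates of Section 4.1 fail with total probability at most $ne^{-2n}\le e^{-\lambda}\le\delta/2$. The construction therefore succeeds with probability at least $1-\delta$. Every object used has polynomial size, and every algorithm runs in polynomial time. ∎
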